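\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\tr}{tr}

\def\I{\mathcal{I}}
\def\SI{\mathcal{SI}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\N{\mathcal{N}}
\def\T{\mathcal{T}}
\def\cO{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\z{\mathbb{Z}}
\def\q{\mathbb{Q}}
\def\kk{\Bbbk}
\def\pt{\partial}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[The genus three Torelli group and characteristic classes]{The second homology of the genus three Torelli group and characteristic classes of surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the second integral homology of the Torelli group of genus three is finitely generated, and that rationally it is not an algebraic representation of the symplectic group. We also prove that the hyperelliptic Torelli group has finitely generated abelianization in every genus at least three.
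\end{abstract}
\maketitle

\section{Introduction}

In this paper we prove the following three results on the Torelli group $\I_g$ of a closed oriented surface of genus $g$ and on its hyperelliptic subgroup $\SI_g$.
\begin{itemize}
\item The group $H_2(\I_3;\z)$ is finitely generated (Theorem \ref{main}).
\item The representation $H^2(\I_3;\q)$ of $\Sp_6(\z)$ is not algebraic (Theorem \ref{nonalg}).
\item The group $H_1(\SI_g;\z)$ is finitely generated for every $g\geq3$ (Theorem \ref{hyp}).
\end{itemize}

The cohomology of $\I_g$ is the ring of characteristic classes of homologically trivial surface bundles. Kajiura, Matsuyuki and Terashima \cite{KMT}, following \cite{Kaw,MT}, obtain such classes by a map of Chern--Weil type from the cohomology of a Lie algebra of derivations. One would like to know how much of the cohomology can be reached in this way. A class coming from a continuous cochain lies in a finite-dimensional algebraic representation of $\Sp_{2g}$. So the first questions in each degree are whether the homology of $\I_g$ is finitely generated, and whether it is algebraic.

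The first homology is finitely generated for $g\geq3$ \cite{Jo}, but not for $g=2$ \cite{Me}. Minahan and Putman \cite{MP} determined the second rational homology in large genus. Gaifullin \cite{G3} recently proved that $H_k(\I_g)$ is finitely generated, and rationally algebraic, for $k\leq g-2$. It is infinitely generated for $2g-3\leq k\leq 3g-5$ \cite{Me,H1,BBM,G1}. Thus $H_2(\I_3)$ is the only undecided group in degree two, and also the only one in genus three. The evidence pointed to infinite generation, since \cite{G2} exhibits an infinitely generated term $E^3_{0,2}$ in a spectral sequence converging to $H_\bullet(\I_3)$. Our first result shows that $H_2(\I_g;\z)$ is in fact finitely generated for every $g$, and that finite generation persists beyond the range $k\leq g-2$. Our second result shows that algebraicity does not: in genus three there are characteristic classes of degree two which are not of Chern--Weil type.

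The finiteness problem for $\SI_g$ is raised in \cite{H2,Ma}. An infinite generating set was found in \cite{BMP}, and $H_{g-1}(\SI_g)$ is infinitely generated \cite{BCM}. In particular the bound $g\geq3$ in our third result is sharp.

We take from \cite{G3} the idea of combining bounded generation of $\Sp_{2g}(\z)$ with a finiteness property of each single transvection. There this property comes from the connectivity of the complex of homologous curves, which is insufficient in degree $g-1$. We use instead the whole complex of cycles of \cite{BBM}, with the weight function used in \cite{HM}. Two further facts are needed. One is the simple connectivity of a complex of curves on the six-holed sphere. The other is the vanishing of certain coinvariants in the twisted homology of a configuration space.

We do not decide whether $\I_3$ is finitely presented or whether $\SI_g$ is finitely generated. Nor do we treat $H_k(\I_g)$ for $g\geq4$ and $g-1\leq k\leq 2g-4$.

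The plan is as follows. Section 2 gives finiteness criteria for modules. In Section 3 we study two-point configuration spaces and apply them to stabilizers of curves. Section 4 contains the finiteness theorems, for genus three in Subsections 4.1--4.3 and for hyperelliptic bundles in Subsection 4.4. In Section 5 we construct a non-algebraic class from bitangents of plane quartics and evaluate it on a bundle over a torus.

\section{Modules over the symplectic group}

\subsection{Transvections}
Let $\Sigma_g$ be a closed oriented surface of genus $g\geq2$, $\Gamma_g$ its mapping class group, and $H=H_1(\Sigma_g)$. Homology is integral unless coefficients are shown. The \textbf{Torelli group} $\I_g$ is the kernel of $\Gamma_g\to\Sp(H)$. The Dehn twist $T_c$ along a curve of class $x$ acts on $H$ by the transvection $t_x(h)=h+\langle x,h\rangle x$. For $\langle a,b\rangle=0$ we put $u_{a,b}=t_{a+b}t_a^{-1}t_b^{-1}$. The elements $t_a,t_b,u_{a,b}$ commute, and
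\begin{equation}\label{quad}
t_{ma+nb}=t_a^{m^2}\,t_b^{n^2}\,u_{a,b}^{mn}.
\end{equation}

\begin{defi}
Let $t$ be an automorphism of an abelian group $A$. An element $v\in A$ is \textbf{$t$-finite} if the elements $t^nv$, $n\in\z$, span a finitely generated group. We call $t$ \textbf{locally finite} if every element is $t$-finite.
\end{defi}

An element is $t$-finite if and only if it is killed by a polynomial in $t$ whose leading and constant coefficients are $\pm1$. Hence local finiteness passes to submodules, quotients, extensions and direct sums. An element which is finite for each of several commuting automorphisms is finite for every product of their powers.

\subsection{Finiteness criteria}
The first two lemmas follow the strategy of \cite{G3}.

\begin{lem}\label{bounded}
Let $Q\subset\Sp(H)$ be a subgroup containing the level two subgroup, and let $A$ be a finitely generated $\z[Q]$-module. If $t_x^2$ is locally finite on $A$ for every primitive $x$, then $A$ is a finitely generated abelian group.
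\end{lem}
\begin{proof}
By Tavgen's theorem \cite{Ta}, $\Sp(H)$ is a product of finitely many root subgroups. These are generated by elements $t_a$ and $u_{a,b}$, so $\Sp(H)=\langle t_{x_1}\rangle\cdots\langle t_{x_m}\rangle$ for some primitive vectors $x_i$. Reduce the exponents modulo $2$ and move the remainders to the left. This shows that $Q$ is a finite union of sets $q\langle t_{y_1}^2\rangle\cdots\langle t_{y_m}^2\rangle$ with $q\in Q$. Each factor carries a finitely generated subgroup of $A$ into a finitely generated subgroup.
\end{proof}

\begin{lem}\label{fgmod}
$H_2(\I_3)$ is a finitely generated $\z[\Sp(H)]$-module.
\end{lem}
\begin{proof}
The groups $\Gamma_3$ and $\Sp(H)$ are of type $FP_\infty$. So $H_\bullet(\I_3)$ is the homology of a complex of finitely generated free $\z[\Sp(H)]$-modules. The modules $H_0$ and $H_1$ are finitely generated over $\z$ by \cite{Jo}, and therefore of type $FP_\infty$. By the two-out-of-three property, the modules of boundaries and cycles $B_0,Z_1,B_1,Z_2$ are successively of type $FP_\infty$.
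\end{proof}

For a prime $p$, let $\kk_p$ be the fraction field of $\mathbb{F}_p[H]$. We call the inclusion $H\to\kk_p^\times$ the \textbf{generic character}. The next lemma is a variant of a theorem of Bergman \cite{Be}.

\begin{lem}\label{support}
Let $A$ be a finitely generated $\z[H]$-module whose annihilator is invariant under a finite index subgroup of $\Sp(H)$. If $A\otimes_{\z[H]}\kk_p=0$ for every prime $p$, then $A$ is a finitely generated abelian group.
\end{lem}
\begin{proof}
Let $\p$ be a minimal prime over the annihilator. It is again invariant under a finite index subgroup. Let $\rho:\z[H]\to\z[H]/\p$ be the projection. It suffices to show that $\rho(H)$ is finite.

Suppose that $\rho(y)$ has infinite order. Write $f\in\p$ as $\sum_jf_j$, with $f_j$ supported on $\{h;\langle y,h\rangle=j\}$. For infinitely many $n$ we have
\[0=\rho(t_y^nf)=\sum_j\rho(f_j)\rho(y)^{nj},\]
so every $f_j$ lies in $\p$. If $\rho(H)$ is infinite, such vectors $y$ span $H\otimes\q$. Then $\p$ is spanned by integer multiples of group elements, so $\p\subset(p)$ for some $p$. Hence $(p)$ lies in the support of $A$, which contradicts $A\otimes\kk_p=0$ by Nakayama's lemma.
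\end{proof}

\section{Configuration spaces and stabilizers of curves}

\subsection{Twisted homology of surfaces}\label{twisted}
Let $S$ be an oriented surface and $\rho:H_1(S)\to R^\times$ a character with values in a commutative ring. There is an intersection pairing $H_1(S;\rho)\otimes H_1(S;\rho^{-1})\to R$. We use two standard rules; compare \cite{Su}.

First, let $s$ be a simple closed curve with $\rho(s)=1$. A trivialization of the local system along $s$ gives classes $s\in H_1(S;\rho)$ and $\bar s\in H_1(S;\rho^{-1})$. With a suitable sign convention, $T_s$ acts by
\begin{equation}\label{PL}
v\longmapsto v+\langle v,\bar s\rangle s.
\end{equation}

Second, let $d$ be a multicurve such that $\rho(d_i)-1$ is a unit for each component $d_i$. Then $H_1(S;\rho)=H_1(S,d;\rho)$ is a direct sum over the pieces cut out by $d$, and the class of $s$ is the sum of the arcs into which $d$ cuts it. The curve obtained by twisting $s$ along $d_i$ consists of the same arcs. The ratio of the coefficients of two arcs which meet on $d_i$ is multiplied by $\rho(d_i)^{\pm1}$.

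\subsection{Two-point configuration spaces}
Put $\Conf(S)=\{(z_1,z_2)\in S\times S;\ z_1\neq z_2\}$. For two characters $\rho_1,\rho_2$ we have the Gysin sequence of the diagonal,
\begin{multline}\label{gysin}
\cdots\to H_{j-1}(S;\rho_1\rho_2)\to H_j(\Conf(S);\rho_1\boxtimes\rho_2)\\
\to H_j(S\times S;\rho_1\boxtimes\rho_2)\to H_{j-2}(S;\rho_1\rho_2)\to\cdots.
\end{multline}

\begin{lem}\label{low}
Let $\rho$ be a character with values in a field. Suppose that either $S=\Sigma_2$ and $\rho\neq1$, or $S$ is a two-holed torus and $\rho$ is non-trivial on the boundary circles. Then $H_j(\Conf(S);\rho\boxtimes\rho^{-1})=0$ for $j\leq1$.
\end{lem}
\begin{proof}
The homology $H_\bullet(S;\rho^{\pm1})$ is concentrated in degree one, where it has dimension two, and the intersection pairing is perfect. So $S\times S$ has no twisted homology in degrees $\leq1$. For $j=2$ the last map in \eqref{gysin} is this pairing, hence surjective.
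\end{proof}

By Nakayama's lemma, the same vanishing holds for any local system of rank one over a Noetherian local ring which reduces to $\rho\boxtimes\rho^{-1}$. For such a local system, $H_2$ therefore commutes with reduction to the residue field.

\begin{lem}\label{key}
Let $S=\Sigma_2$, and let $\rho$ be the generic character with values in $\kk=\kk_p$. A linear form on $H_2(\Conf(S);\rho\boxtimes\rho^{-1})$ which is invariant under all Dehn twists along separating curves is zero.
\end{lem}
\begin{proof}
By \eqref{gysin} this homology group has dimension $4+3=7$. We describe it by deforming the first character. Let $(\cO,\m)$ be the localization of the group ring $\kk[H_1(S)]$ at its augmentation ideal, and put $\tilde\rho(h)=\rho(h)[h]\in\cO^\times$. A subscript $0$ denotes reduction modulo $\m$.

The module $V=H_1(S;\tilde\rho)$ is free of rank two, and $H_1(S;\rho^{-1})=V_0^*$. A basis of $V$ identifies $H_2(S\times S;\tilde\rho\boxtimes\rho^{-1})=V\otimes_\kk V_0^*$ with $M_2(\cO)$. The last map of \eqref{gysin} becomes $X\mapsto\tr X_0\in\kk$. So $H_2(\Conf(S);\tilde\rho\boxtimes\rho^{-1})$ maps onto
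\[L=\{X\in M_2(\cO);\ \tr X\in\m\}\simeq\cO^3\oplus\m.\]
Reducing modulo $\m$ and comparing dimensions, we obtain
\[H_2(\Conf(S);\rho\boxtimes\rho^{-1})\simeq L/\m L.\]
A separating twist with matrix $r=1+N$ on $V$ acts by $X\mapsto rXr_0^{-1}$.

Every linear form on $L/\m L$ can be written as
\[X\longmapsto\tr(BX_0)+\pt(\tr X),\qquad B=\begin{pmatrix}\beta&\beta'\\ \beta''&0\end{pmatrix}\in M_2(\kk),\]
where $\pt:\cO\to\kk$ is a $\kk$-linear derivation. Such a derivation is determined by the homomorphism $\delta:H_1(S)\to\kk$ given by $\delta(h)=\pt[h]$. If the form is invariant, then testing it on traceless $X\in M_2(\kk)$ shows that $r_0^{-1}Br_0+r_0^{-1}\pt r-B$ is a scalar $c$. That is,
\begin{equation}\label{inv}
\pt N=N_0B-BN_0+c(1+N_0).
\end{equation}

Let $d$ be any non-separating curve. Complete it to a pants decomposition by non-separating curves $b_1,b_2$ with $[d]=[b_1]+[b_2]$. Put $\xi=\tilde\rho(b_1)$, $\eta=\tilde\rho(b_2)$ and $z=\xi\eta$. Choose a separating curve $s$ which avoids $b_1,b_2$ and meets $d$ twice. Then $s=s_1+s_2$, with one arc in each pair of pants. We have $\langle s_i,\bar s_j\rangle=0$ for $i\neq j$, and
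\[\kappa:=\langle s_1,\bar s_1\rangle=-\langle s_2,\bar s_2\rangle=\pm\frac{(1-\xi)(1-\eta)}{1-z}.\]
The first equality follows from $\langle s,\bar s\rangle=0$. For the second, close $s_1$ up to a loop around $b_1$ and subtract $(1-\xi)/(1-z)$ times a parallel of $d$, to obtain an absolute cycle. This parallel meets a parallel copy of the arc twice, with weights $1$ and $-\eta$ up to a common sign.

In particular $s_1,s_2$ is a basis of $V$, and $\kappa_0\neq0,-1$. Twisting $s$ along $d$ gives separating curves of class $z^ns_1+s_2$ for all $n\in\z$. By \eqref{PL} their twists have
\[N=\kappa\begin{pmatrix}1&-z^n\\ z^{-n}&-1\end{pmatrix}.\]
Omitting the subscript $0$, the entries $(1,1)$, $(1,2)$ and $(2,1)$ of \eqref{inv} read
\begin{align*}
\pt\kappa&=-\kappa(\beta''z^n+\beta'z^{-n})+(1+\kappa)c_n,\\
\pt\kappa/\kappa+n\delta(d)&=-\beta-2\beta'z^{-n}+c_n,\\
\pt\kappa/\kappa-n\delta(d)&=\beta-2\beta''z^{n}+c_n.
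\end{align*}
By the first equation $c_n$ is a Laurent polynomial in $z^n$, and by the second so is $n\delta(d)$. The latter vanishes whenever $p$ divides $n$, and $z$ is not a root of unity. Thus $\delta(d)=0$. Since $d$ was arbitrary, $\pt=0$.

Now $c_n$ has no constant term by the first equation. The other two give $\beta=0$ and $c_n=0$. The first then gives $\beta'=\beta''=0$.
\end{proof}

\subsection{Stabilizers in genus three}
We write $\I=\I_3$, and $\I_M$ for the stabilizer in $\I$ of a multicurve $M$. It fixes every component of $M$ \cite{Iv}.

\begin{thm}\label{stab}
Let $c_1,c_2$ be disjoint oriented curves on $\Sigma_3$ with linearly independent classes $a_1,a_2$. There is a mapping class fixing $c_1,c_2$ and inducing $u_{a_1,a_2}$ whose action by conjugation is locally finite on $H_2(\I_{c_1})$ and on $H_1(\I_{c_1\cup c_2})$.
\end{thm}
\begin{proof}
The stabilizer of the oriented curve $c_1$ in $\Gamma_3$, modulo the central subgroup $\langle T_{c_1}\rangle$, is the pure mapping class group $G$ of $\Sigma_2$ with two marked points. It contains $\I_{c_1}$ and the point-pushing group $P=\pi_1\Conf(\Sigma_2)$ as normal subgroups. Put $H'=H_1(\Sigma_2)=a_1^\perp/a_1$.

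A braid whose two strands have homology classes differing by $a\in H'$ acts on $H$ as $u_{a_1,a}$, modulo powers of $t_{a_1}$. So $K=P\cap\I_{c_1}$ is the kernel of the difference map $P\to H'$, and $H_\bullet(K)=H_\bullet(\Conf(\Sigma_2);\z[H'])$. Moreover $P$ acts trivially on $\I_{c_1}/K$. As our mapping class we take the push of one point along a parallel of $c_2$, corrected by a power of $T_{c_1}$.

Consider the Hochschild--Serre spectral sequence of $K\subset\I_{c_1}$, a spectral sequence of $\z[H']$-modules. By Lemma \ref{low}, a power of the augmentation ideal kills $H_0(K)$ and $H_1(K)$. Hence it kills $E^2_{2,0}$ and $E^2_{1,1}$. The module $E^2_{0,2}=H_2(K)_{\I_{c_1}}$ is finitely generated over $\z[H']$. Its annihilator is $\Sp(H')$-invariant, because $G$ acts on it semilinearly. Twists along separating curves of $\Sigma_2$ belong to $\I_{c_1}$, so Lemma \ref{key} gives $E^2_{0,2}\otimes\kk_p=0$ for all $p$. By Lemma \ref{support} it is a finitely generated abelian group. This proves the first assertion.

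For the second, let $S$ be the two-holed torus obtained by cutting $\Sigma_2$ along $c_2$. The group $K'=P\cap\I_{c_1\cup c_2}$ is the kernel of the difference map $\pi_1\Conf(S)\to H_1(S)$. Our mapping class acts trivially on $\I_{c_1\cup c_2}/K'$, and it acts on $H_1(K')$ as a boundary class $u\in H_1(S)$. By Lemma \ref{low}, a power of $u-1$ kills $H_1(K')$.
\end{proof}

\section{Finiteness of characteristic classes}

\subsection{Curves on the six-holed sphere}
Consider a sphere with three black points $p_1,p_2,p_3$ and three white points $q_1,q_2,q_3$.

\begin{defi}
An essential curve is \textbf{monochromatic} if all the points on one of its sides have the same color. Let $\D$ be the full subcomplex of the curve complex spanned by these curves.
\end{defi}

We study $\D$ by Morse theory of a product of linear forms, as is done for hyperplane arrangements in \cite{KP}.

\begin{lem}\label{sphere}
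The complex $\D$ is connected and simply connected.
\end{lem}
\begin{proof}
The expression
\[F=\prod_{i<j}(p_i-p_j)^3(q_i-q_j)^3\Big/\prod_{i,j}(p_i-q_j)^2\]
is M\"obius invariant, so it is a unit on the affine threefold $M_{0,6}$. Consider the boundary divisors of $\overline{M}_{0,6}$ on which points of colors $pp$, $ppp$, $pq$ or $ppq$ collide. The orders of $F$ along them are $3$, $9$, $-2$ and $-1$, and likewise with the colors exchanged. So all orders are non-zero, and the positive ones belong to the monochromatic curves.

Put $f=\log|F|$. A Hermitian metric on the logarithmic tangent bundle of $\overline M_{0,6}$ gives a complete metric on $M_{0,6}$ in which $|df|$ is bounded. As all residues of $dF/F$ are non-zero, $|df|$ is bounded away from zero outside a compact set. Thus the critical set is a compact analytic subset of an affine variety, hence finite. Near each critical point we perturb $f$ by the real part of a small linear function, cut off further out. We obtain a Morse function which is pluriharmonic near its critical points, so they all have index $3$.

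Let $\widetilde M$ be the universal cover of $M_{0,6}$, and put $A=\{f\leq-R\}\subset\widetilde M$ for large $R$. Up to homotopy, $\widetilde M$ is obtained from $A$ by attaching $3$-cells. So $A$ is connected and simply connected.

The space $\widetilde M$ is Teichm\"uller space. It is the interior of the universal cover of the real oriented blow-up of $\overline M_{0,6}$ along its boundary. The boundary faces of this manifold with corners are connected and indexed by essential curves, and a set of faces meets exactly when the curves are disjoint. Choose invariant open collars $U_d$ of the faces with the same intersection pattern. The function $f$ is bounded below outside $\bigcup_{d\in\D}U_d$. So these collars cover $A$, and a partition of unity gives a map $A\to\D$.

Given an edge path $d_0,d_1,\dots$ in $\D$, choose a path which runs successively through the corresponding faces and meets no other face. Along it $|F|$ extends continuously by zero, so a small push into the interior moves it into $A$. Its image in $\D$ is homotopic to the edge path, and it can be chosen closed when the edge path is closed. Hence $A\to\D$ is surjective on $\pi_0$ and $\pi_1$.
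\end{proof}

\subsection{The complex of cycles}
Let $g=3$ and fix a primitive vector $x\in H$. For an oriented multicurve $M$ with pairwise non-isotopic components, put
\[P_M=\Big\{(k_c)\in\mathbb{R}_{\geq0}^M;\ \sum_{c\in M}k_c[c]=x\Big\}.\]
We call $P_M$ a \textbf{cell} if it has a point with all $k_c>0$, and no non-zero combination of the components with non-negative coefficients is null-homologous. A cell is a compact polytope with integral vertices. Its tangent space is spanned by the boundaries of the \textbf{pieces} of $\Sigma_3$ cut along $M$, so its dimension is the number of pieces minus one. The cells form the \textbf{complex of cycles} $\B$, which is contractible \cite{BBM}.

\begin{defi}
The \textbf{rank} of $P_M$ is the rank of the span of the classes $[c]$, $c\in M$. We denote by $Y\subset\B$ the subcomplex of cells of rank at most two. The \textbf{weight} is the function $w=\sum k_c$, and a cell is \textbf{level} if $w$ is constant on it.
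\end{defi}

The orientation of $M$ divides the boundary circles of each piece into incoming and outgoing ones. A cell is level exactly when each piece has equally many of both. In that case every piece has Euler characteristic at most $-2$. So a level cell is a vertex or an edge, and is of one of the following types.
\begin{itemize}
\item Rank one: a single curve, or two homologous curves.
\item Rank two: a vertex whose piece is a four-holed torus, or an edge whose pieces are a four-holed sphere and a two-holed torus. The multicurve of such an edge is $c_1\cup c_1'\cup c_2$, with $c_1'$ homologous to $c_1$.
\item Rank three: a vertex whose piece is a six-holed sphere, or an edge whose pieces are two four-holed spheres.
\end{itemize}

\begin{lem}\label{rank}
We have $H_k(\B,Y)=0$ for $k\leq2$.
\end{lem}
\begin{proof}
The face of a cell $\tau$ on which $w$ is maximal is a level cell. We call it the top face of $\tau$.

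Suppose that the top face $\sigma=P_M$ has rank at most two. We claim that $\tau\subset Y$. Each curve of $\tau$ outside $M$ occurs in a face $P_{M\cup N}\supset\sigma$ of dimension $\dim\sigma+1$. Here $N$ divides one piece into two parts, and is outgoing for one part $A$. Moving from $\sigma$ into this face, the derivative of $w$ is
\begin{equation}\label{deriv}
|N|+\mathrm{out}(A)-\mathrm{in}(A),
\end{equation}
where $\mathrm{in}$ and $\mathrm{out}$ count the boundary circles coming from $M$. This number is negative and $\mathrm{in}(A)\leq2$, so $|N|=1$. Then $[N]$ lies in the span of $M$, which proves the claim.

Filter the cellular chain complex $C_\bullet(\B,Y)$ first by the maximum of $w$ and then by the dimension of the top face. By the claim, the associated graded complex is $\bigoplus_\sigma C^\sigma$. Here $\sigma=P_M$ runs over the level cells of rank three, and $C^\sigma$ is spanned by all cells with top face $\sigma$.

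For such $\sigma$ all pieces are planar, so every additional curve $d$ separates its piece. Call $d$ descending if \eqref{deriv} is negative for $N=d$ with one of its two orientations, and give it this orientation. Near an interior point of $\sigma$, a cell $P_{M\cup N}$ is a product $\sigma\times\mathbb{R}_{\geq0}^N$. So it has top face $\sigma$ exactly when all curves of $N$ are descending. Conversely, any set $N$ of disjoint descending curves gives a cell. Indeed, a non-negative null-homologous combination of $M\cup N$ has total weight at most zero by \eqref{deriv}, and therefore vanishes. Thus
\[H_k(C^\sigma)=\tilde H_{k-\dim\sigma-1}(D_\sigma),\]
where $D_\sigma$ is the simplicial complex of descending curves.

If $\sigma$ is a vertex, color the incoming circles black and the outgoing circles white. Then $D_\sigma=\D$, and Lemma \ref{sphere} applies. If $\sigma$ is an edge, $D_\sigma$ is the join of two non-empty sets, so it is connected. In both cases $H_k(C^\sigma)=0$ for $k\leq2$.
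\end{proof}

\subsection{Homologically trivial bundles of genus three}
We write $H^\I_\bullet$ for $\I$-equivariant homology. Let $(Z,Z')$ be a pair of subcomplexes of $\B$ which is invariant under all lifts of an element $t\in\Sp(H)$ fixing $x$. We use the following observation.
\begin{itemize}
\item[$(*)$] If for each cell $P_M$ of $Z$ not in $Z'$ some multitwist along $M$ induces a non-zero power of $t$, then $t$ is locally finite on $H_\bullet^\I(Z,Z')$.
\end{itemize}
In fact, the $E^1$-term of the equivariant spectral sequence is a direct sum of groups $H_j(\I_M)$, and a multitwist along $M$ centralizes $\I_M$.

\begin{thm}\label{main}
The abelian group $H_2(\I_3;\z)$ is finitely generated.
\end{thm}
\begin{proof}
By Lemmas \ref{bounded} and \ref{fgmod}, it suffices to show that $t_x$ is locally finite on $H_2(\I)=H_2^\I(\B)$. By Lemma \ref{rank}, this group is a quotient of $H_2^\I(Y)$.

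Let $Y_0\subset Y$ be the graph formed by the level cells of rank two. Any other cell of $Y$ either contains a curve of class $x$, or contains three pairwise non-proportional classes in an isotropic plane through $x$. In the latter case the squares of these classes span the symmetric square of the plane over $\q$. So in both cases a multitwist induces a non-zero power of $t_x$. By $(*)$, $t_x$ is locally finite on $H_2^\I(Y,Y_0)$. It remains to treat the image of $H_2^\I(Y_0)$.

The graph $Y_0$ is a disjoint union of $\I$-invariant graphs $Z$, indexed by the pair of homology classes $a_1,a_2$ which occur in their cells. Fix one, and let $A\subset H_2(\I)$ be the image of $H_2^\I(Z)$. By $(*)$, $t_{a_1}$ and $t_{a_2}$ are locally finite on $A$. Since $x$ is an integral combination of $a_1$ and $a_2$, by \eqref{quad} we only need the same for $u=u_{a_1,a_2}$.

Let $Z_i\subset Z$ consist of the cells which have only one curve of class $a_i$. Then $Z=Z_1\cup Z_2$, and $Z_1\cap Z_2$ is the set of vertices. We have the $u$-equivariant Mayer--Vietoris sequence
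\[H_2^\I(Z_1)\oplus H_2^\I(Z_2)\to H_2^\I(Z)\to H_1^\I(Z_1\cap Z_2).\]
The last group is a direct sum of groups $H_1(\I_{c_1\cup c_2})$. The curve of class $a_i$ is locally constant on $Z_i$, so the map $H_2^\I(Z_i)\to H_2(\I)$ factors through a direct sum of groups $H_2(\I_{c_i})$. By Theorem \ref{stab}, $u$ is locally finite on all these groups. Hence it is locally finite on $A$.
\end{proof}

\begin{rem}
Together with \cite{Jo,Me,H1,BBM}, this shows that $H_k(\I_3;\z)$ is finitely generated if and only if $k\neq3,4$.
\end{rem}

\subsection{Hyperelliptic bundles}
Let $\Sigma_g\to S^2$ be a double cover branched over a set $B$ of $2g+2$ points. The \textbf{hyperelliptic Torelli group} $\SI_g$ is the centralizer of the covering involution in $\I_g$. By \cite{BH} it is identified with a normal subgroup of the mapping class group $\Mod(S^2,B)$.

We call a curve or a loop \textbf{odd} or \textbf{even} according to its monodromy in the double cover. By \cite{BMP}, $\SI_g$ is generated by the squares of the twists along odd curves. The hyperelliptic mapping class group acts on $H_1(\SI_g)$ through its image $Q\subset\Sp(H)$, which contains the level two subgroup \cite{AC}.

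\begin{lem}\label{push}
Let $W\subset S^2$ be a set of $2h+2\geq6$ branch points, and let $*\notin W$ be a further marked point. Let $\N\subset\Mod(S^2,W,*)$ be generated by the squares of the twists along odd curves. Then the push of $*$ along any even loop is locally finite on $H_1(\N)$.
\end{lem}
\begin{proof}
Let $S$ be the double cover branched over $W$, and let $\Pi=\pi_1(S^2\setminus W,*)$ be the point-pushing group, with standard generators $e_i$. Its even subgroup is $\pi_1(S\setminus W)$. Let $K$ be the kernel of $\pi_1(S\setminus W)\to H_1(S)$, so that $\Pi/K=H_1(S)\rtimes\z/2$.

The group $K$ is normally generated by the $e_i^2$ and the $(e_1e_ie_j)^2$ for $1<i<j$, since these relations make the elements $e_1e_i$ commute. The push along a simple odd loop is a quotient of two commuting twists along odd curves. Hence $K\subset\N$. The generators of $\N$ act trivially on $\Pi/K$, so $[\Pi,\N]\subset K$. For an even loop $\gamma$, the group $(\gamma-1)H_1(\N)$ therefore lies in the image of $A=H_1(K)_\N$. It suffices to show that $A$ is finitely generated over $\z$.

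The module $A$ is finitely generated over $\z[H_1(S)]$, and $\Mod(S^2,W,*)$ acts on it semilinearly. By Lemma \ref{support}, we must show that for the generic character $\rho$ every $\N$-invariant linear form $\lambda$ on $H_1(S\setminus W;\rho)$ vanishes. By the description of $K$, this space is spanned by the loops around the punctures and by the preimages $s$ of curves around three branch points.

Such a curve $s$ separates $S$, and $\rho$ is non-trivial on both sides. So $\bar s\neq0$ in $H_1(S;\rho^{-1})$ by the Mayer--Vietoris sequence. Invariance under \eqref{PL} then gives $\lambda(s)=0$.

Now take a disc containing exactly two branch points $w,w'$. Its preimage is an annulus $E$ with boundary holonomy $z^{\pm1}$, where $z$ has infinite order. An arc separating $w$ from $w'$ lifts to two arcs $\sigma_1,\sigma_2$ across $E$. They form a basis of $H_1(E\setminus W,\pt E;\rho)=H_1(E\setminus W;\rho)$. Complete the arc outside the disc to a curve around $w$ and two further branch points $w_1,w_2$. Its preimage has class
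\[s=s^++(\sigma_1-\rho(b)\sigma_2)+s^-.\]
Here $s^\pm$ are the two arcs outside $E$, and $b$ is a suitably oriented lift of the curve around $w_1,w_2$.

Twist $n$ times along the boundary of the disc. By Subsection \ref{twisted}, this multiplies each of $s^\pm$ by $z^{n}$ or $z^{-n}$ and keeps the middle term. As $\lambda$ kills all the resulting curves, $\lambda(\sigma_1)=\rho(b)\lambda(\sigma_2)$. A different pair $w_1,w_2$ gives a different value of $\rho(b)$. Hence $\lambda(\sigma_1)=\lambda(\sigma_2)=0$, and $\lambda$ kills the loops around $w$ and $w'$.
\end{proof}

\begin{thm}\label{hyp}
For $g\geq3$, the abelian group $H_1(\SI_g;\z)$ is finitely generated.
\end{thm}
\begin{proof}
There are finitely many orbits of odd curves, so $H_1(\SI_g)$ is finitely generated over $\z[Q]$. By Lemma \ref{bounded}, it suffices to show that the class $v=[T_s^2]$ of an essential odd curve $s\subset S^2$ is $t_x^2$-finite for each primitive $x$.

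The two sides $D_1,D_2$ of $s$ are covered by subsurfaces of genera $h_1\leq h_2$, and $h_2\geq2$ since $g\geq3$. Write $x=m_1a_1+m_2a_2$, where $a_i$ is a primitive class in the subsurface over $D_i$. The class $a_i$ is represented by a lift of an even curve $c_i\subset D_i$. Indeed, every non-zero class modulo $2$ is so represented. The image of the braid group of $D_i$ contains the level two subgroup \cite{AC}, which is transitive on the primitive vectors in a given class modulo $2$.

The twist $T_{c_i}$ fixes $v$ and induces $t_{a_i}^2$. If $d$ is a band sum of $c_1$ and $c_2$, then $\varphi=T_dT_{c_1}^{-1}T_{c_2}^{-1}$ induces $u_{a_1,a_2}^{\pm2}$. By \eqref{quad}, we only need to show that $v$ is $\varphi$-finite.

Let $D\subset D_1$ be the disc bounded by $c_1$, and put $W=B\setminus D$. Then $|W|\geq2h_2+2\geq6$. In the mapping class group of the complement of $D$, consider the subgroup generated by the squares of the odd twists. It maps to $\SI_g$, so it contains no non-trivial power of the boundary twist $T_{c_1}$. Collapsing $D$ to a point $*$ therefore identifies it with the group $\N$ of Lemma \ref{push}. The class $v$ comes from $H_1(\N)$, and $\varphi$ becomes the push of $*$ along an even loop. So the lemma applies.
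\end{proof}

\section{Example of a non-algebraic characteristic class}

In this section we construct a class in $H^2(\I_3;\q)$ and evaluate it on a surface bundle over a torus. A finite-dimensional representation of $\Sp(H)$ over $\q$ is \textbf{algebraic} if it extends to the algebraic group $\Sp_{2g}$. The units used below are suggested by the description of pointed quartics in \cite{Lo,Bv}.

Let $\T$ be the Torelli space of genus three, which is a $K(\I_3,1)$, and let $\T^\circ$ be the locus of plane quartics. The theta characteristics of the curves in $\T$ are indexed by quadratic forms on $H/2H$. Over $\T^\circ$, each of the $28$ odd ones gives a holomorphic form $\omega_\theta$, unique up to a scalar, whose divisor $2p+2q$ is cut out by a bitangent. Distinct $\theta$ give disjoint divisors.

Fix distinct odd characteristics $\theta,\theta_1,\theta_2$. Let $\mathcal{W}\to\T^\circ$ be the branched double cover which orders the two points $p,q$ belonging to $\theta$. On $\mathcal W$ we have the nowhere vanishing function
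\[f=\frac{(\omega_{\theta_1}/\omega_{\theta_2})(p)}{(\omega_{\theta_1}/\omega_{\theta_2})(q)},\]
and its winding class $[f]\in H^1(\mathcal W;\q)$. The point $p-q$ of the Jacobian gives a map from $\mathcal W$ to the torus $(H\otimes\mathbb{R})/H$. So each $v\in\Hom(H,\q)$ gives a class $v_{\mathcal W}\in H^1(\mathcal W;\q)$.

Both classes change sign when $p$ and $q$ are exchanged, so $[f]\cup v_{\mathcal W}$ descends to $\T^\circ$. It is anti-invariant under $-1\in\Sp(H)$. The complement $\T\setminus\T^\circ$ is a smooth divisor fixed pointwise by $-1$. By the Gysin sequence, $\T$ and $\T^\circ$ thus have the same anti-invariant rational cohomology. We obtain a linear map
\[\alpha:\Hom(H,\q)\to H^2(\I_3;\q).\]

The map $\alpha$ is equivariant for the level two subgroup. The stabilizer of $\theta$ in $\Sp(H)$ acts on the other $27$ odd characteristics as the Weyl group of $E_6$ acts on the lines of a cubic surface. So it contains an element $\gamma$ exchanging $\theta_1$ and $\theta_2$. This element inverts $f$, whence
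\begin{equation}\label{anti}
\gamma\circ\alpha\circ\gamma^{-1}=-\alpha.
\end{equation}

Next we show that $\alpha\neq0$ for a suitable triple. Fix an elliptic curve $(E,o)$ and a curve $C$ of genus two. Choose distinct points $e,e_2\in E$ of order two, distinct Weierstrass points $w,w_2\in C$, and an even theta characteristic $\vartheta$ of $C$. On the curves near $E\cup_{o=y}C$, for $y\in C$, take the odd characteristics
\[\theta=(\cO(e-o),\cO(w)),\quad\theta_1=(\cO_E,\vartheta),\quad\theta_2=(\cO(e_2-o),\cO(w_2)).\]
For general $y$, their effective divisors $D,D_1,D_2$ specialize to $e+w$, to the unique divisor of $\vartheta(y)$ on $C$, and to $e_2+w_2$, respectively; see \cite{Co}. For $y$ outside a finite set containing the Weierstrass points, these three divisors are disjoint and avoid the node, and the nearby smooth curves are quartics.

Let $\ell$ be a homologically non-trivial loop in $C$ avoiding this finite set. Let $y$ run along $\ell$, and smooth the node with a plumbing parameter $t$ on a small circle. This gives a homologically trivial bundle over a torus $T^2$. Its classifying map lifts to $\mathcal W$, with $p$ near $w$ and $q$ near $e$.

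For fixed $y$, the total space over the $t$-disc is smooth, and $E\cdot E=-1$. Up to a multiple of the central fiber, the divisor of $\omega_{\theta_1}/\omega_{\theta_2}$ is $2D_1-2D_2+mE$ for some $m$. Intersecting with $E$ gives $m=-2$. Hence $f$ has winding number $2$ on the $t$-circle.

The section $p-q$ of the Jacobian extends over the $t$-disc, with value $(w-y,o-e)\in J(C)\times E$ at $t=0$. So $v_{\mathcal W}$ vanishes on the $t$-circle, and takes the value $-v(\ell)$ on the other factor. Therefore
\[\langle\alpha(v),[T^2]\rangle=\pm2\,v(\ell),\]
and $\alpha\neq0$.

The level two subgroup is Zariski dense in $\Sp_6$. If the image of $\alpha$ were contained in an algebraic subrepresentation, then $\alpha$ would be equivariant for all of $\Sp(H)$. This contradicts \eqref{anti}. We have proved the following.

\begin{thm}\label{nonalg}
The image of $\alpha$ is not contained in any algebraic subrepresentation of $H^2(\I_3;\q)$. In particular, $H^2(\I_3;\q)$ is a finite-dimensional representation of $\Sp_6(\z)$ which is not algebraic.
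\end{thm}

\begin{rem}
The construction of \cite{KMT,MT} concerns bundles with a section. The pullback from $H^2(\I_3;\q)$ to the Torelli group with a marked point is equivariant, and it is injective because the Euler characteristic of the fiber is non-zero. So some class $\alpha(v)$ lies outside the image of the Chern--Weil map on continuous cochains.
\end{rem}

\end{document}
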